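\documentclass{siamltex}
\usepackage{amssymb,amsmath}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]

\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\renewcommand{\i}{\mathbf{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\pa}{\partial}
\newcommand{\Ga}{\Gamma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}

\title{Phaseless Inverse Scattering with One Incident Wave: Generic Obstacles in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a generic smooth sound soft obstacle in $\R^3$ is determined, among all Lipschitz obstacles, by the modulus of a single far field pattern on an arbitrarily small aperture. The obstacle is determined up to translation if the incident wave is a plane wave, and exactly if it is a point source. One residual set of obstacles serves for all wave numbers, incident directions and source positions. No reference object, superposition of waves or smallness assumption is used. The main step is to show that the far field pattern is an irreducible entire function on the complexified sphere. We also treat the intensity of the total field of one point source.
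\end{abstract}

\section{Introduction}

This paper asks whether one intensity pattern is enough to identify an obstacle. By an obstacle we mean a bounded open set $D\subset\R^3$ with Lipschitz boundary $\Ga_D$ and connected exterior $\R^3\backslash\bar D$. Its outer unit normal is $\nu$. Let $k>0$ and $\Phi(x,y)=e^{\i k|x-y|}/(4\pi|x-y|)$. The incident wave is either a plane wave $u^i=e^{\i kd\cdot x}$, $|d|=1$, or a point source $u^i=\Phi(\cdot,x_s)$, $x_s\notin\bar D$. The total field is $u=u^i+u^s$, where
\begin{eqnarray}
& &\Delta u^s+k^2u^s=0\ \ \mbox{in }\R^3\backslash\bar D,\qquad u^s=-u^i\ \ \mbox{on }\Ga_D,\label{p1}\\
& &r\Big(\frac{\pa u^s}{\pa r}-\i ku^s\Big)\to0\ \ \mbox{as }r=|x|\to\infty.\label{p2}
\end{eqnarray}
Solutions satisfying \eqref{p2} are called outgoing, and their complex conjugates incoming. The far field pattern is defined by $u^s(r\theta)=r^{-1}e^{\i kr}u^\infty_D(\theta)+O(r^{-2})$, $\theta\in S^2$. The inverse problem is to find $D$ from $|u^\infty_D|$ for one incident wave. The data and the unknown surface are then both described by one real function of two variables. For a plane wave the data do not change when $D$ is translated.

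Detectors at high frequencies usually record only intensities. Chen and Huang \cite{ch} showed that, for distant sources and receivers surrounding the obstacle, reverse time migration gives asymptotically the same image from $|u|$ as from data with phase. There, as in the formulas of Novikov \cite{nov}, the phase is encoded in the interference with the incident wave. No such reference is present in $|u^\infty_D|$. The problem with these data and one plane wave was posed by Kress and Rundell \cite{kr} in the plane and by Ivanyshyn and Kress \cite{ik} in $\R^3$, and it was solved numerically in those papers. The uniqueness theorems that we know of need much more. They concern the radius of a small ball \cite{lz}, or convex obstacles at high frequency \cite{maj}, or they use infinitely many incident waves together with superpositions or a known reference ball \cite{xzz1,xzz2,zg}. For media and an interval of frequencies see \cite{kli}.

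Even with the phase, uniqueness for one wave is a classical question, known as Schiffer's problem. It holds among small obstacles \cite{cs}, among polyhedra \cite{ar}, and among obstacles with nowhere analytic boundary \cite{hns}. Counterexamples for general obstacles were found recently \cite{non1,non2}. An exceptional set must therefore be expected in any theorem for one wave.

We prove that a meagre exceptional set suffices, and that the phase is not needed. There is a residual set $\G$ of $C^\infty$ obstacles such that each $D\in\G$ is determined among \emph{all} obstacles by $|u^\infty_D|$ on any open subset of $S^2$, for \emph{any} one incident wave of \emph{any} wave number. For a plane wave this is meant up to translation (Theorem \ref{main}). The theorem is one of generic uniqueness. It gives no stability estimate, and it does not decide the question for a prescribed obstacle.

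The proof has two parts. First we show that the zero set of $u^\infty_D$ on the complexified sphere is generically an irreducible curve. That irreducibility removes the ambiguity of the phase is a classical idea in Fourier phase retrieval \cite{bs,sh}, and so is the idea of forcing it by adding point masses \cite{fbd}. Here the far field depends nonlinearly on the shape and only small real deformations are allowed. We place exponentially small bumps on an analytic boundary. In one large shell of the complex sphere they turn the far field into an exponential sum, whose zeros we connect along a graph, in the spirit of the pair-of-pants decomposition \cite{mik}. The second part is a transversality argument in the tradition of \cite{uhl,hen}. It shows that none of the fields compatible with the data vanishes on a surface in the exterior of $D$.

In section 2 we recall the domain derivative. Section 3 is devoted to the recovery of the phase and section 4 to the recovery of the obstacle. In section 5 we extend the result to the intensity of the total field, which is the kind of data used in \cite{ch}.

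\section{The far field pattern and the domain derivative}

Let $\Ob$ be the set of obstacles with $C^\infty$ boundary. For $D\in\Ob$ and a small real function $\phi$ on $\Ga_D$, let $D_\phi$ be the obstacle bounded by $\{y+\phi(y)\nu(y)\}$. The maps $\phi\mapsto D_\phi$, $\phi\in C^\infty(\Ga_D)$, are charts which make $\Ob$ a second countable Baire space. Obstacles with real analytic boundary are dense in it. A set is residual if its complement is meagre. We regard $k$ as part of the incident wave, so that the plane waves form a manifold of dimension 3 and the point sources one of dimension 4.

Put $j=\pa_\nu u$ on $\Ga_D$. Then $u^s(x)=-\int_{\Ga_D}\Phi(x,y)j(y)ds(y)$, see \cite{ck}. Hence $u^\infty_D(\theta)=-f_D(-\i k\theta)/4\pi$, where
\begin{equation}\label{f}
f_D(\zeta)=\int_{\Ga_D}j(y)e^{\zeta\cdot y}ds(y),\qquad \zeta\in Q:=\{\zeta\in\C^3:\zeta\cdot\zeta=-k^2\}.
\end{equation}
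The dot product is bilinear. We always write $\zeta=\xi+\i\eta$, so that $\xi\cdot\eta=0$ and $|\eta|^2=|\xi|^2+k^2$ on $Q$. The complex surface $Q$ is simply connected, and $f_D$ is holomorphic and of exponential type on it. By Rellich's lemma $f_D\not\equiv0$.

If $e$ solves the Helmholtz equation near $\bar D$, we denote by $U[e]$ the sum of $e$ and the outgoing solution with boundary values $-e$. Thus $u=U[u^i]$. Let $\Lambda$ be the outgoing exterior Dirichlet-to-Neumann map. For $D\in\Ob$ it is a classical pseudodifferential operator with principal symbol $-|\sigma|$, $\sigma\in T^*\Ga_D$, see \cite{tay}.

\begin{lem}\label{lem:der}
Let $D\in\Ob$. The function $\pa_\nu U[e]$ for the obstacle $D_\phi$, pulled back to $\Ga_D$, depends smoothly in $C(\Ga_D)$ on small $\phi\in C^4(\Ga_D)$, on $k$, and on any smooth parameters in $e$. Denote by $\de_\phi$ the derivative at $0$ in the direction $\phi$. Then, with a real function $\kappa$ on $\Ga_D$,
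\begin{eqnarray}
\de_\phi\,\pa_\nu U[e]&=&-\Lambda(\phi\,\pa_\nu U[e])-\kappa\phi\,\pa_\nu U[e],\label{d1}\\
\de_\phi\int_{\Ga_D}e\,j\,ds&=&\int_{\Ga_D}\phi\,j\,\pa_\nu U[e]\,ds.\label{d2}
\end{eqnarray}
\end{lem}

\begin{proof}
Truncate the exterior by a large sphere and pull it back to a fixed domain. This gives a uniquely solvable elliptic problem whose coefficients depend smoothly on $(\phi,k)$, so smoothness follows from Schauder estimates. It is well known \cite{kir,pot} that $\de_\phi U[e]$ is the outgoing solution with boundary values $-\phi\,\pa_\nu U[e]$. On $\Ga_D$ the gradient of $U[e]$ is normal and $\pa_\nu^2U[e]=-\kappa\,\pa_\nu U[e]$, where $\kappa$ is the sum of the principal curvatures. This gives \eqref{d1}.

Next, $\int e\,j\,ds=\int(e\,\pa_\nu u^s-u^s\pa_\nu e)ds$, and the right hand side can be computed on a fixed nearby surface. Its derivative is therefore $\int_{\Ga_D}(e\,\pa_\nu v-v\,\pa_\nu e)ds$ with $v=\de_\phi u$. Green's formula for the two outgoing solutions $v$ and $U[e]-e$ turns this into $-\int v\,\pa_\nu U[e]ds$, which is \eqref{d2}.
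\end{proof}

\begin{lem}\label{lem:j}
Let $D\in\Ob$. Neither $j$ nor the tangential field $J=\Im(\bar j\nabla j)$ vanishes on a nonempty open subset of $\Ga_D$.
\end{lem}

\begin{proof}
Otherwise $cj$ is real on some open set, for a constant $c\ne0$. Then $\Im(cu)$ has zero Cauchy data there, so $cu$ is real in the whole exterior. For a plane wave this is impossible because $u^s\to0$ at infinity. For a point source $u$ would be both outgoing and incoming, hence zero.
\end{proof}

\section{Recovery of the phase}

Let $h(\xi)=\max_{y\in\bar D}\xi\cdot y$. In the next four lemmas $D\in\Ob$ has a real analytic boundary, and $\K$ is a compact set of incident waves whose sources, if any, lie outside $\bar D$. All constants are uniform on $\K$.

\begin{lem}\label{lem:geo}
There is $\de_0>0$ such that, if $y\in\Ga_D$, $|v|=1$ and $y\cdot v\ge h(v)-\de_0$, then $|\nu(y)-v|\le1/10$ and $(y'-y)\cdot\nu(y)\le|y'-y|/2$ for all $y'\in\Ga_D$.
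\end{lem}

\begin{proof}
Let $\Ga_D$ have interior and exterior tangent balls of radius $r_0$, and put $\de_0=r_0/200$. Since $y-r_0\nu+r_0v\in\bar D$, we have $1-\nu\cdot v\le1/200$. This is the first claim. If the second fails, the exterior ball gives $|y'-y|>r_0$. Then $(y'-y)\cdot v>2r_0/5>\de_0$, which is impossible.
\end{proof}

\begin{lem}\label{lem:wkb}
There are $\de\in(0,\de_0)$ and $C>0$ such that, for $\zeta\in Q$ with $|\xi|\ge C$ and $y\in\Ga_D$, the field $U_\zeta=U[e^{\zeta\cdot x}]$ satisfies
\begin{equation}\label{w1}
|\pa_\nu U_\zeta(y)-2\,\zeta\cdot\nu(y)\,e^{\zeta\cdot y}|\le Ce^{\xi\cdot y}+Ce^{h(\xi)-\de|\xi|}.
\end{equation}
Moreover $|f_D(\zeta)|\le Ce^{h(\xi)-\de|\xi|}$.
\end{lem}

\begin{proof}
Put $t=|\xi|$, $v=\xi/t$ and $\omega=\zeta/t$. On the cap $\{y\in\Ga_D:y\cdot v\ge h(v)-\de_0\}$ we have $\Re\omega\cdot\nu\ge9/10$. By the Cauchy--Kovalevskaya theorem there is an analytic phase $\psi$ near the cap with
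\[
\nabla\psi\cdot\nabla\psi=\omega\cdot\omega,\qquad \psi=\omega\cdot x\ \mbox{ and }\ \pa_\nu\psi=-\omega\cdot\nu\ \mbox{ on }\Ga_D.
\]
We solve the noncharacteristic transport equations
\[
2\nabla\psi\cdot\nabla a_n+a_n\Delta\psi=-\Delta a_{n-1},\qquad a_{-1}=0,
\]
with $a_0=1$ and $a_n=0$, $n\ge1$, on $\Ga_D$. By the analytic WKB estimate \cite[Theorem 9.3]{sj}, $|a_n|\le C_1^{n+1}n^n$ in a complex neighbourhood of fixed size. This is uniform in $\omega$, which stays in a compact set. Let $a$ be the sum of $t^{-n}a_n$ over $n\le t/(eC_1)$. Since $t^2\omega\cdot\omega=-k^2$, we get $(\Delta+k^2)(ae^{t\psi})=e^{t\psi}O(e^{-ct})$ for some $c>0$. The derivatives of $a$ are bounded.

In normal coordinates $x=y+s\nu(y)$ we have $\Re\psi\le y\cdot v-s/2$ for $0\le s\le s_0$, with $s_0$ small. Take a cutoff $\chi$ supported in this collar over the cap, and equal to 1 where $y\cdot v\ge h(v)-\de_0/2$ and $s\le s_0/2$. Then $U_\zeta-e^{\zeta\cdot x}+\chi ae^{t\psi}$ solves an outgoing exterior problem whose source and boundary values are $O(e^{h(\xi)-\de t})$ in $C^3$, for some $\de>0$. By elliptic estimates its normal derivative obeys the same bound. On $\Ga_D$,
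\[
\pa_\nu(e^{\zeta\cdot x}-\chi ae^{t\psi})=\big((1+\chi)\,\zeta\cdot\nu+O(1)\big)e^{\zeta\cdot y}.
\]
This proves \eqref{w1}, after decreasing $\de$.

Finally, $u$ extends analytically to a fixed neighbourhood of $\Ga_D$, see \cite{mn}. By Green's formula $f_D=\int(e^{\zeta\cdot y}\pa_\nu u-u\,\pa_\nu e^{\zeta\cdot y})ds$ can be computed on an interior parallel surface. On that surface $\xi\cdot y\le h(\xi)-c|\xi|$, which gives the last bound.
\end{proof}

We now perturb $D$ so that its far field becomes an exponential sum in a large shell.

\begin{lem}\label{lem:bump}
Let $M\ge4$ and $\gamma=\de/(20M)$. There are points $y_1,\dots,y_N\in\Ga_D$, no four of them coplanar, constants $c_0,C>0$, and functions $\phi_T\in C^\infty(\Ga_D)$ with $\|\phi_T\|_{C^M}\to0$ as $T\to\infty$, such that the following holds for every wave in $\K$. Put $c_l=j(y_l)$, $\nu_l=\nu(y_l)$, $\eps=e^{-\de T/2}$ and
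\[
A_l(\zeta)=c_l\,(\zeta\cdot\nu_l)\,e^{\zeta\cdot y_l},\qquad \mu(\xi)=\max_l|c_l|e^{\xi\cdot y_l}.
\]
{\rm(i)} For every unit vector $v$ there is $l$ with $y_l\cdot v\ge h(v)-\gamma$ and $|c_l|\ge c_0$.\\
{\rm(ii)} For large $T$ the function $F=f_{D_{\phi_T}}/(2\eps)$ satisfies
\begin{equation}\label{sum}
\Big|F(\zeta)-\sum_lA_l(\zeta)\Big|\le C\mu(\xi),\qquad T\le|\xi|\le2T.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{lem:j}, for each wave and each $v$ there is $y\in\Ga_D$ with $y\cdot v>h(v)-\gamma$ and $j(y)\neq0$. These conditions are open, so by compactness finitely many points give (i). A compact analytic surface contains no planar piece. Hence we can move the points slightly so that no four are coplanar.

Let $r=e^{-3\gamma T}$. Choose $\varphi_l\ge0$ with integral 1, supported within distance $r$ of $y_l$, and with $\|\varphi_l\|_{C^n}\le Cr^{-n-2}$ for $n\le M$. Put $\phi_T=\eps\sum_l\varphi_l$. Then $\|\phi_T\|_{C^M}\le C\eps r^{-M-2}\to0$.

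Pull \eqref{f} back to $\Ga_D$ and apply Taylor's formula. By Lemma \ref{lem:der}, for $T\le|\xi|\le2T$,
\[
f_{D_{\phi_T}}(\zeta)=f_D(\zeta)+\eps\sum_l\int_{\Ga_D}\varphi_l\,j\,\pa_\nu U_\zeta\,ds+O\big(T^2\eps^2r^{-12}e^{h(\xi)}\big).
\]
By \eqref{w1} the $l$-th integral equals $2A_l+O(\mu)+O\big((T^2r+e^{-\de T})e^{h(\xi)}\big)$. Using also the bound on $f_D$, the left hand side of \eqref{sum} is at most
\[
C\mu+Ce^{h(\xi)}\big(e^{-\de T/2}+T^2e^{-3\gamma T}+T^2e^{-\de T/2+36\gamma T}\big).
\]
By (i), $\mu\ge c_0e^{h(\xi)-2\gamma T}$. Since $38\gamma<\de/2$, this proves (ii).
\end{proof}

A zero of a holomorphic function on $Q$ is called simple if the differential does not vanish there. We say that the function is \emph{connected at level $t$} if its zeros with $|\xi|=t$ are simple and lie in one connected component of the set of simple zeros. The next lemma is the core of the paper. It requires no lower bound on the individual coefficients $c_l$, which is why all incident waves can be treated at once.

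\begin{lem}\label{lem:conn}
If $T$ is large, then for every wave in $\K$ the function $F$ in Lemma \ref{lem:bump} is connected at some level $t\in(T,2T)$.
\end{lem}

\begin{proof}
Suppose that this fails for a sequence $T\to\infty$ and a sequence of waves in $\K$. We omit the index of the sequence. After passing to a subsequence, $-T^{-1}\log|c_l|\to\beta_l\in[0,\infty]$. Terms with $\beta_l=\infty$ are negligible and we drop them. For $x\in\R^3$ put
\[
L_l(x)=x\cdot y_l-\beta_l,\qquad L(x)=\max_lL_l(x).
\]
Call $l$ active at $x$ if $L_l(x)=L(x)$. By (i), $L(x)\ge h(x)-\gamma|x|$. So if $l$ is active at $x\neq0$, Lemma \ref{lem:geo} applies to $y_l$ and $v=x/|x|$.

\emph{Step 1. A connected graph.} As no four $y_l$ are coplanar, four of the $L_l$ coincide at only finitely many points. Choose $\tau\in(1,2)$ so that the sphere $S_\tau=\{|x|=\tau\}$ avoids these points and is transversal to all planes $L_l=L_m$ and all lines $L_l=L_m=L_q$. This excludes only finitely many radii. Let $\mathcal T\subset S_\tau$ be the set where at least two indices are active. It is a finite graph. Three indices are active at each vertex, three edges meet there, and the edges are circular arcs. The same picture persists on all spheres in a thin shell $\Sigma=\{||x|-\tau|\le\sigma_0\}$.

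We claim that $\mathcal T$ is connected. Otherwise some simple closed curve in $S_\tau\backslash\mathcal T$ has points of $\mathcal T$ on both sides. A single index $l$ is active on this curve. So the curve lies in the cap $|x/\tau-\nu_l|\le1/10$ and bounds a disc in that cap. At some point of the disc $L_m\ge L_l$ with $m\ne l$, while $L_m<L_l$ on its boundary. Thus $L_m-L_l$ has a local maximum on $S_\tau$ inside the disc. Such a maximum occurs only in the direction of $y_m-y_l$, and this contradicts the second claim of Lemma \ref{lem:geo}.

Two small caps cannot cover the sphere, so $\mathcal T$ is neither empty nor a single circle. Hence every edge ends at vertices.

\emph{Step 2. Local models.} Take points $\zeta_*\in Q$ with $\xi_*/T\to x\in\Sigma$. Along a subsequence $\zeta_*/|\xi_*|\to\omega$, where $\omega\cdot\omega=0$ and $\Re\omega=x/|x|$. On bounded sets the surfaces $Q-\zeta_*$ converge to the plane $\Pi=\{w\in\C^3:w\cdot\omega=0\}$.

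Let $A_l$ be the largest term at $\zeta_*$. Terms that are not active at $x$ are exponentially smaller. For the active ones, $|\zeta\cdot\nu_m|$ is comparable to $T$. In particular the error in \eqref{sum} is $O(|A_l|/T)$ near $\zeta_*$.

Suppose three indices $l,m,q$ are active. By transversality $\Re\omega$ is not in the span of $y_m-y_l$ and $y_q-y_l$. Hence $w_1=w\cdot(y_m-y_l)$ and $w_2=w\cdot(y_q-y_l)$ are coordinates on $\Pi$. If only two indices $l,m$ are active, then $w_1$ is still a coordinate, because $\omega$ is not a multiple of a real vector. In all cases, along a subsequence and locally uniformly in $w=\zeta-\zeta_*$,
\begin{equation}\label{model}
F/A_l\to1+b_1e^{w_1}+b_2e^{w_2}.
\end{equation}
Here $b_1,b_2$ are the limits of $A_m/A_l$ and $A_q/A_l$ at $\zeta_*$, and absent terms are zero.

The limit has only simple zeros. Therefore, for large $T$, all zeros of $F$ with $\xi/T\in\Sigma$ are simple, and at each of them the two largest terms have comparable size. Fix a small $\eps_0>0$. We say that a zero is of \emph{vertex type} if its third largest term is at least $\eps_0$ times the largest in modulus, and of \emph{edge type} otherwise. For a zero of vertex type, $\xi/T$ is within $o(1)$ of the line $L_l=L_m=L_q$ through a vertex of $\mathcal T$, near that vertex.

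\emph{Step 3. Vertices.} Fix a vertex. Let $\Omega$ be the set of $\zeta\in Q$ such that $\xi/T\in\Sigma$ is near this vertex and the three numbers $|c_l|e^{\xi\cdot y_l}$, $|c_m|e^{\xi\cdot y_m}$, $|c_q|e^{\xi\cdot y_q}$ are equal. Then $\xi$ runs over a segment and $\eta$ over a circle, so $\Omega$ is connected.

For $\zeta_*\in\Omega$ the coefficients in \eqref{model} are bounded away from $0$ and $\infty$. The zero set of the limit is then a smooth connected curve. Indeed, up to translation it is the graph of the multivalued function $w_2=\log(-1-e^{w_1})$, all of whose branches are permuted around $w_1=\i\pi$. By compactness and the implicit function theorem we obtain two facts for large $T$. First, every point of $\Omega$ has a zero of $F$ within a fixed distance. Second, for each fixed $K$, any two zeros within distance $K$ of the same point of $\Omega$ are joined by a path of simple zeros.

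Chaining along $\Omega$, we see that all zeros within a fixed distance of $\Omega$ lie in one component of the set of simple zeros. This includes all zeros of vertex type near the given vertex with $||\xi|/T-\tau|\le\sigma_0/2$.

\emph{Step 4. Edges.} Consider a zero of edge type whose largest terms are $A_l$ and $A_m$. Let $e$ be the unit vector along $y_m-y_l$. By \eqref{model}, the tangent line of the zero set makes an angle $O(\eps_0)+o(1)$ with the line $\{w\cdot e=0\}$ in the tangent plane of $Q$. The rotation field $V(\zeta)=e\times\zeta$ lies in the latter line. So its orthogonal projection $\tilde V$ on the tangent line of the zero set satisfies $|\tilde V-V|\le C\eps_0T$, with $C$ independent of $\eps_0$.

Start at a zero of edge type with $|\xi|=\tau T+O(1)$ and follow the flow of $\tilde V$ or $-\tilde V$ as long as the zero stays of edge type. The pair $\{l,m\}$ cannot change during this time. For times up to $2\pi$ the trajectory stays within $C\eps_0T$ of the rigid rotation about $e$. That rotation carries $\xi/T$, up to $o(1)$, along the circle $S_\tau\cap\{L_l=L_m\}$.

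Just beyond an endpoint of an edge, a third function $L_q$ is strictly larger than $L_l$ and $L_m$. So the trajectory cannot pass the endpoint by more than $O(\eps_0)$. If $\eps_0$ is small compared with $\sigma_0$ and with the distances between vertices, the trajectory therefore reaches a zero of vertex type, and it satisfies $||\xi|/T-\tau|\le\sigma_0/2$ throughout. Thus every zero at level $\tau T$ belongs to one of the components found in Step 3.

Finally, choose $\zeta_*$ with $|\xi_*|=\tau T$, with $\xi_*/T$ tending to the midpoint of an edge, and with $|c_l|e^{\xi_*\cdot y_l}=|c_m|e^{\xi_*\cdot y_m}$. Then $b_1\ne0=b_2$ in \eqref{model}, so $F$ has a zero of edge type within bounded distance of $\zeta_*$. The flows from this zero in the two directions end at the two endpoints of the edge. Hence adjacent vertices have the same component. Since $\mathcal T$ is connected, $F$ is connected at level $\tau T$, a contradiction.
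\end{proof}

We call a holomorphic function on $Q$ \emph{irreducible} if its divisor is empty or is one irreducible curve with multiplicity one.

\begin{thm}\label{thm:irr}
There is a residual set of $D\in\Ob$ such that $f_D$ is irreducible for every incident wave.
\end{thm}

\begin{proof}
Choose countably many compact sets $\K$ of incident waves which contain arbitrarily small neighbourhoods of every wave. Fix one of them and an integer $R$. We work in the open set of obstacles whose closure avoids the sources in $\K$. Let $\mathcal U$ be the set of $D$ such that, for every wave in $\K$, the function $f_D$ is connected at some level $t>R$.

Connectedness at level $t$ is stable under small changes of $k$ and of the function on compact sets. Indeed, the zeros at that level form a compact subset of a connected, relatively compact, open piece of a smooth curve, and the implicit function theorem applies along this piece. As $\K$ is compact, $\mathcal U$ is open. By Lemmas \ref{lem:bump} and \ref{lem:conn}, with $M$ arbitrary, and by the density of analytic obstacles, $\mathcal U$ is dense.

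Hence, outside a meagre set of $D$, every $f_D$ is connected at arbitrarily high levels. An irreducible component of its zero set is connected and unbounded, since $\C^3$ contains no compact analytic curve. So it meets all high levels. At a level where $f_D$ is connected, any two components thus contain simple zeros that are joined by a path of simple zeros. They must coincide and have multiplicity one.
\end{proof}

For a function $f$ on $Q$ put $f^*(\zeta)=\overline{f(-\bar\zeta)}$. On the sphere $-\i kS^2$ we have $f^*=\bar f$.

\begin{lem}\label{lem:phase}
Let $f,g$ be holomorphic and of exponential type on $Q$, with $f$ irreducible. If $|g|=|f|$ on a nonempty open subset of $-\i kS^2$, then
\[
g=c\,e^{z\cdot\zeta}f\quad\mbox{or}\quad g=c\,e^{z\cdot\zeta}f^*,\qquad\mbox{with }|c|=1,\ z\in\R^3.
\]
\end{lem}

\begin{proof}
By analytic continuation $gg^*=ff^*$ on $Q$. Comparing divisors, $g$ has the divisor of $f$ or that of $f^*$. After replacing $f$ by $f^*$ if necessary, $g=e^pf$ with $p$ holomorphic on $Q$.

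The surface $Q$ contains the lines $\zeta_0+\C n$ with $\zeta_0\in Q$ and $n\cdot n=n\cdot\zeta_0=0$. Every null vector $n$ occurs in this way. On such a line, if $f$ does not vanish identically there, $e^p$ is an entire quotient of functions of exponential type. So it is of exponential type and $p$ is affine. By continuity $p$ is affine on all these lines.

The component $p_l$ of $p$ in the spherical harmonics of degree $l$ is a weighted average of rotations of $p$, so it has the same property. For $l\ge2$ the homogeneous harmonic polynomial $p_l$ therefore vanishes on all null vectors. It is then divisible by $\zeta\cdot\zeta$, hence zero. Thus $p=\alpha+z\cdot\zeta$. Since $\Re p=0$ on $-\i kS^2$, $\alpha$ is imaginary and $z$ is real.
\end{proof}

\section{The uniqueness analysis}

Lemma \ref{lem:phase} leaves a finite dimensional family of candidates for the scattered field of a competing obstacle. To describe them, put
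\[
s^+(x)=-\int_{\Ga_D}\Phi(x,y)j(y)ds(y),\qquad s^-(x)=-\int_{\Ga_D}\overline{\Phi(x,y)}j(y)ds(y),\qquad x\notin\bar D.
\]
Then $s^+=u^s$, the field $s^-$ is incoming, and $s^--s^+$ extends analytically to $\R^3$. For $|c|=1$ and $z\in\R^3$ put
\[
g^+(x)=\bar c\,u^i(z+x),\qquad g^-(x)=c\,\overline{u^i(z-x)}.
\]
We shall show that generically $g^\pm+s^\pm$ vanishes on no surface in the exterior of $D$. We start with two standard facts.

\begin{lem}\label{lem:na}
For $D$ in a residual subset of $\Ob$ the following holds. A real analytic function on a connected open set that vanishes on a nonempty open piece of $\Ga_D$ is identically zero.
\end{lem}

\begin{proof}
Fix a rational box, a coordinate direction and an integer $M$. Consider the obstacles whose boundary in the box is the graph of a function $\psi$ with $|\pa^\alpha\psi|\le M^{|\alpha|+1}\alpha!$ for all $\alpha$. These bounds pass to $C^\infty$ limits, and they are destroyed by adding a small nonzero bump. So these obstacles form a nowhere dense set, and generically $\Ga_D$ has no analytic piece.

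If a nonzero analytic function vanishes on a piece of $\Ga_D$, then some derivative $B$ of its real or imaginary part vanishes on the piece while $\nabla B$ does not. Near a point where $\nabla B\neq0$, the boundary is the analytic surface $B=0$.
\end{proof}

\begin{lem}\label{lem:tr}
Let $P$ be a finite dimensional manifold. Let $\mathcal F(D,p)$ be a Banach space valued map on an open subset of $\Ob\times P$, which in each chart is of class $C^1$ in $(\phi,p)\in C^4\times P$. Then the set of $D$ for which there is $p$ with
\[
\mathcal F(D,p)=0,\qquad \mathrm{rank}\,(\phi\mapsto\de_\phi\mathcal F(D,p))>\dim P
\]
is meagre.
\end{lem}

\begin{proof}
Take such a pair $(D,p_0)$ and let $n=\dim P+1$. Choose smooth $\phi_1,\dots,\phi_n$ and $n$ linear functionals whose values on the $\de_{\phi_i}\mathcal F$ form an invertible matrix. For small $\phi$ and $t\in\R^n$, and $p$ near $p_0$, the equation $\mathcal F(D_{\phi+\sum t_i\phi_i},p)=0$ forces $t=t(\phi,p)$, a $C^1$ function of $p$. For fixed $\phi$ these $t$ form a null set. So the obstacles near $D$ that admit a zero in a small compact neighbourhood of $p_0$ form a relatively closed set with empty interior. Countably many such neighbourhoods cover all the pairs.
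\end{proof}

Only real $\phi$ are allowed in \eqref{d2}. The next lemma shows that they nevertheless move the fields $s^\pm$ in all complex directions.

\begin{lem}\label{lem:onto}
For $D$ in a residual subset of $\Ob$ the following holds for every incident wave, each sign, and all distinct points $x_1,\dots,x_9\notin\bar D$ different from the source. The real linear map $\phi\mapsto(\de_\phi s^\pm(x_i))_{i=1}^9$ is onto $\C^9$.
\end{lem}

\begin{proof}
Let $\Psi=\Phi$ or $\bar\Phi$ according to the sign. By \eqref{d2}, the map fails to be onto exactly when there is $\lambda\in\C^9\backslash\{0\}$ such that $w=U[\sum_i\lambda_i\Psi(x_i,\cdot)]$ satisfies
\[
\mathcal F:=\Re(j\,\pa_\nu w)=0\quad\mbox{on }\Ga_D.
\]
We regard $\mathcal F$, pulled back in charts, as a $C(\Ga_D)$-valued function of $D$ and of finitely many parameters. By Lemma \ref{lem:tr} it suffices to show that $\phi\mapsto\de_\phi\mathcal F$ has infinite rank at every zero.

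At a zero we have $\pa_\nu w=\i\rho\bar j$ on the open set where $j\ne0$, with $\rho$ smooth and real. If $\rho$ were constant on an open subset, unique continuation would give $w=\i\rho\bar u$. This is impossible, since $w$ is singular at some $x_i$. By Lemma \ref{lem:j} there is therefore a point where $j$, $\nabla\rho$ and $J$ are all nonzero. For $\phi$ supported near that point, \eqref{d1} and $\mathcal F=0$ give, near the point,
\[
\de_\phi\mathcal F=\Im\big[\rho\bar j\Lambda(j\phi)+j\Lambda(\bar j\rho\phi)\big].
\]

The operator $\Lambda-\bar\Lambda$ is smoothing, because the outgoing and the incoming solutions with the same boundary values differ by a solution vanishing on $\Ga_D$. Let $\Lambda_0=(\Lambda+\bar\Lambda)/2$ and
\[
B=\frac1{2\i}(\bar j\Lambda_0j-j\Lambda_0\bar j).
\]
Modulo a smoothing operator, $\de_\phi\mathcal F=(\rho B-B\rho)\phi$. The operator $B$ has order $0$ and principal symbol $\i J\cdot\sigma/|\sigma|$. Hence $\rho B-B\rho$ has order $-1$ and principal symbol
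\[
-\nabla\rho\cdot\nabla_\sigma\frac{J\cdot\sigma}{|\sigma|}=-\frac{(\nabla\rho\cdot\sigma^\perp)(J\cdot\sigma^\perp)}{|\sigma|^3}\not\equiv0.
\]
A pseudodifferential operator of finite rank is smoothing, so the rank is infinite.
\end{proof}

\begin{lem}\label{lem:nodal}
For $D$ in a residual subset of $\Ob$, no function $g^\pm+s^\pm$ vanishes on a piece of a Lipschitz surface in $\R^3\backslash\bar D$. This holds for all incident waves and all $c,z$.
\end{lem}

\begin{proof}
Call a line rational if it contains two rational points. A piece of a Lipschitz surface contains nine distinct points $x_i$ lying on rational lines, and we may take them different from the source and from the singular point of $g^\pm$.

Fix nine rational lines, the sign and the type of the wave. Let $\mathcal F=((g^\pm+s^\pm)(x_i))_{i=1}^9$. The parameters are the positions of the $x_i$ on their lines, the incident wave, $c$ and $z$. Their number is at most $9+4+1+3=17$. The function $g^\pm$ does not depend on $D$. So for $D$ as in Lemma \ref{lem:onto}, the map $\phi\mapsto\de_\phi\mathcal F$ has rank 18 for all parameters. By Lemma \ref{lem:tr}, $\mathcal F$ has no zero for $D$ outside a meagre set. There are only countably many choices of lines.
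\end{proof}

Let $\G$ be the intersection of the residual sets in Theorem \ref{thm:irr} and Lemmas \ref{lem:na} and \ref{lem:nodal}. We can now prove our main result.

\begin{thm}\label{main}
The residual set $\G\subset\Ob$ has the following property. Let $D\in\G$ and let $D'$ be any obstacle. Let $k>0$, and let $u^i$ be a plane wave or a point source located outside $\bar D\cup\bar D'$. Suppose that
\[
|u^\infty_{D'}|=|u^\infty_D|\quad\mbox{on a nonempty open subset of }S^2.
\]
Then $D'$ is a translate of $D$. If $u^i$ is a point source, then $D'=D$.
\end{thm}

\begin{proof}
Let $u'$ be the total field of $D'$. It is continuous up to $\Ga_{D'}$ and vanishes there. By Theorem \ref{thm:irr} and Lemma \ref{lem:phase}, either $f_{D'}=ce^{z\cdot\zeta}f_D$ or $f_{D'}=ce^{z\cdot\zeta}f_D^*$. We refer to these cases by the signs $+$ and $-$, and put
\[
W(x)=\bar c\,u'(z+x)\quad\mbox{or}\quad W(x)=c\,\overline{u'(z-x)},\qquad E=\pm(D'-z).
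\]
Then $W=0$ on $\Ga_E$, and $W-g^\pm$ is analytic outside $\bar E$. By \eqref{f} and Rellich's lemma,
\begin{equation}\label{eq}
W-g^\pm=s^\pm
\end{equation}
for large $|x|$. Hence \eqref{eq} holds in the unbounded component $G$ of $\R^3\backslash(\bar D\cup\bar E)$.

Suppose that $\pa G$ contains a point of $\Ga_D\backslash\bar E$. Near that point the exterior side of $\Ga_D$ lies in $G$, so $s^\pm$ extends analytically across $\Ga_D$. Then so does $u$. As $u$ vanishes on $\Ga_D$, Lemma \ref{lem:na} gives $u\equiv0$, which is false.

Suppose next that $\pa G$ contains a point of $\Ga_E\backslash\bar D$. Then $g^\pm+s^\pm$ vanishes on a piece of $\Ga_E$ outside $\bar D$, contrary to Lemma \ref{lem:nodal}.

Therefore $\pa G\subset\Ga_D\cap\Ga_E$. Both exteriors are connected, so both equal $G$, and $E=D$.

Now $g^\pm+s^\pm$ and $u=u^i+s^+$ both vanish on $\Ga_D$. Their difference is analytic in $\R^3$ except for at most two points off $\Ga_D$. By Lemma \ref{lem:na},
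\begin{equation}\label{last}
g^\pm+s^\pm=u^i+s^+.
\end{equation}

We show that the sign $-$ is impossible. For a point source, \eqref{last} would say that $u$ is both incoming and outgoing, hence zero. For a plane wave, $g^-$ is a constant multiple of $u^i$, and letting $|x|\to\infty$ gives $g^-=u^i$. Then $u^s=s^-$ is both outgoing and incoming, which contradicts $f_D\not\equiv0$.

So the sign is $+$ and $D'=D+z$. Moreover \eqref{last} reads $\bar c\,u^i(z+x)=u^i(x)$. For a point source the two singular points must coincide, so $z=0$.
\end{proof}

We remark that if $u^\infty_{D'}=u^\infty_D$ with the phase, one may take $c=1$, $z=0$ in this proof, and obtains $D'=D$. Thus Schiffer's problem has a positive answer for $D\in\G$, for every incident wave and with no restriction on the competing obstacle. Since $\G$ is residual in every open subset of $\Ob$, the theorem also applies to generic obstacles of positive curvature, or of any prescribed topological type.

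\section{Extensions}

We finally consider the intensity of the total field of a point source, measured by receivers in the far zone. The data are $|u^\infty_D(\theta)+e^{-\i k\theta\cdot x_s}/4\pi|$. One source turns out to be enough.

\begin{thm}\label{total}
Fix $x_s\in\R^3$, and consider the open set of $D\in\Ob$ such that $x_s$ lies outside the convex hull of $\bar D$. It contains a residual subset whose members have the following property. If, for some $k>0$, an obstacle $D'$ with $x_s\notin\bar D'$ produces the same modulus of the total far field of $\Phi(\cdot,x_s)$ on a nonempty open subset of $S^2$, then $D'=D$.
\end{thm}

\begin{proof}
We first show that $f_D-e^{\zeta\cdot x_s}$ is generically irreducible for all $k$. In Lemma \ref{lem:bump} take $\de$ small compared with the distance $d_s$ from $x_s$ to the convex hull. Choose the $y_l$ so that no four of them and $x_s$ are coplanar. The sum in \eqref{sum} acquires the term $A_s=-e^{\zeta\cdot x_s}/(2\eps)$. We write it with the factor $T$ in place of $\zeta\cdot\nu_l$, so that $c_s=-1/(2\eps T)$ and $L_s(x)=x\cdot x_s+\de/2$. Steps 2--4 of Lemma \ref{lem:conn} are unchanged.

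In Step 1 let $L$ still denote the maximum over $l\neq s$, and consider a separating curve. If an index $l\ne s$ is active on it, the only new case is that $x_s-y_l$ points into the cap around $\nu_l$. But then $L_s>L_l$ on that cap, which is impossible.

If $s$ is active on the curve, each side contains a local maximum of some $L_m-L_s$, located in the direction of $y_m-x_s$. The directions from $x_s$ to the points of the convex hull form a connected set. On it $L-L_s\ge\tau(d_s-\gamma)-\de/2>0$, so it does not meet the curve. Both maxima then lie on the same side, a contradiction.

The graph has a vertex, because $L>L_s$ on almost a hemisphere, and one small cap cannot cover that. The proof of Theorem \ref{thm:irr} now gives generic irreducibility.

Take such a $D$ in $\G$, and apply Lemma \ref{lem:phase} to the total far fields. Define $W$, $E$ and $G$ as in the proof of Theorem \ref{main}. In $G$, away from the two source points, we obtain
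\[
W=u^i+s^+\qquad\mbox{or}\qquad W=\overline{u^i}+s^-.
\]
The right hand sides are among the functions in Lemma \ref{lem:nodal}, with parameters $(1,0)$ and $(1,2x_s)$ for $(c,z)$. So $E=D$ as before. In the second case Lemma \ref{lem:na} gives $\overline{u^i}+s^-=u$, and $u$ would be both incoming and outgoing. In the first case $W=u$. Comparing the singular points gives $z=0$, and thus $D'=D$.
\end{proof}

The dimension is essential to the method. In the plane the complexified circle is a curve and the zeros of the far field are isolated points, so irreducibility is not available. We do not know whether Theorem \ref{main} holds there.

\end{document}
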